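# Exploded and logarithmic Gromov–Witten invariants coincide

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a projective log smooth variety, such as a simple normal crossings pair or the central fibre of a degeneration. We prove that Parker's symplectic virtual class for the explosion of $X$ equals the algebraic virtual class of Gross–Siebert and Abramovich–Chen. The equality holds in every genus, in the homology of the moduli space and of its logarithmic modifications. For degenerations it holds for each tropical curve separately. We also identify the refined de Rham cohomology of an exploded pair with the direct limit of the cohomology of its logarithmic blow-ups.

## 1. Introduction

Parker developed de Rham theory on exploded manifolds [P1] in order to define Gromov–Witten invariants relative to normal crossings divisors, with a gluing formula [P6, P8]. Gross–Siebert [GS], Chen [Ch] and Abramovich–Chen [AC] defined such invariants algebraically. In 2011 Parker predicted that the two programs "will turn out to define identical invariants" [P3, §1], and he repeated the expectation in [P6, §1]. We prove it.

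The best previous results known to me are these.

- For trivial log structures, Li–Tian [LT] and Siebert [Si] identified their symplectic virtual classes with the algebraic one.
- For smooth divisors, Abramovich–Marcus–Wise [AMW] identified the various algebraic theories with each other.
- In general, Parker [P3, P9] matched the two moduli problems, but not their virtual classes.
- Maulik–Ranganathan [MR] reconstruct the logarithmic invariants of a pair from the absolute invariants of its strata. Their argument is algebraic and does not involve exploded invariants.

### Setting

Let $S$ be $\operatorname{Spec}\mathbb C$, either with the trivial log structure or as the standard log point with generator $\delta$. Let $X\to S$ be projective and log smooth, with a fine saturated (fs) Zariski log structure. Let $\mathbf X$ be its explosion; in the second case this means the fibre over $\delta=\mathfrak t$. As in Parker's work, we assume that $\mathbf X$ is basic. This holds for simple normal crossings pairs and degenerations.

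Fix a genus $g$, a curve class, and $n$ labelled points with contact orders. Let $M$ be the stack of basic stable log maps with these data. It is a proper Deligne–Mumford stack [GS, ACMW], with virtual dimension $d$. Let $\mathcal K$ be any embedded Kuranishi structure for the corresponding curves in $\mathbf X$, and let $[\mathcal K]$ be Parker's virtual class.

A *subdivision* $\mathcal K'\to\mathcal K$ is a refinement given by compatible rational subdivisions of the tropical cones of the charts. Over the log point, these are the cones over the tropical polytopes. It determines a log modification $M'\to M$, which has its own virtual class (§3). The trivial subdivision is allowed.

Over the log point we extract a root of $\delta$ so that $X$, $M$ and $M'$ are saturated over $S$. This only rescales the tropical part of $\mathbf X$, and the new algebraic virtual class pushes forward to the old one.

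### Results

**Theorem A.**

1. The holomorphic curves in $\mathcal K'$ form a topological orbispace canonically isomorphic to $M'$.
2. Let $h$ be a $C^{\infty,\underline1}$ map from $\mathcal K'$ to a closed oriented manifold $N$, and let $\alpha$ be a closed $2d$-form on $N$. Then
$$\int_{[\mathcal K]}h^*\alpha=\big\langle h^*[\alpha],[M']^{\rm vir}\big\rangle .$$
After shrinking $\mathcal K$, every class in $H^{2d}(M';\mathbb R)$ has the form $h^*[\alpha]$. So the two virtual classes are equal in $H_{2d}(M';\mathbb R)$.
3. Over the log point, with $M'=M$, the equality holds separately for the contribution of each rigid tropical curve. The contributions are those of [P6, §7] on the left and of [ACGS] on the right.

Parker's insertions lie in the refined cohomology ${}^rH^*$ of [P1, §9]. The next theorem identifies them with the insertions used in logarithmic geometry.

**Theorem B.** Let $Y$ be a smooth proper variety or Deligne–Mumford stack with a simple normal crossings divisor. Pullback of forms gives an isomorphism
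$$\varinjlim_{Y'}H^*(Y';\mathbb R)\ \cong\ {}^rH^*(\operatorname{Expl}Y),$$
where $Y'$ runs over the smooth log blow-ups of $Y$.

Call a $C^{\infty,\underline1}$ map $\mathrm{ev}:\mathcal K'\to\operatorname{Expl}Y$ *algebraic* if on holomorphic curves it is induced by a log morphism $M'\to Y$. Evaluation at the marked points and stabilization to $\overline{\mathcal M}_{g,n}$ are examples.

**Corollary C.** Let $\mathrm{ev}$ be algebraic, and let $\theta$ be any closed refined form on $\operatorname{Expl}Y$. Represent $[\theta]$ on a blow-up $Y'$, and let $M''=M'\times_YY'$ be the fs fibre product. Then
$$\int_{[\mathcal K]}\mathrm{ev}^*\theta\wedge\prod_i\psi_i^{k_i}=\int_{[M'']^{\rm vir}}\mathrm{ev}^*[\theta]\prod_i\psi_i^{k_i}.$$

Section 7 deduces that logarithmic invariants are symplectic deformation invariants and that Parker's Gromov–Witten classes are algebraic.

Two things are not compared here. Over the log point, Parker also integrates forms that detect vanishing cycles and define no class on $M'$. We also do not treat punctured invariants with negative contact orders.

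### Method

As in [LT, Si], a rescaled Kuranishi section converges to the normal cone. The difficulty is that Parker's charts are not holomorphic, and their sections need not be differentiable in ordinary coordinates across the boundary strata.

We extend the universal log map to a nearly holomorphic family over an *algebraic* chart. From this family we build a common stabilization of the algebraic chart and of an arbitrary chart of Parker's (Theorem 4.1). The rest is a computation of local degrees, which needs only continuity across strata.

## 2. The input from exploded manifolds

On exploded manifolds, "smooth" will mean $C^{\infty,\underline1}$. Tangent bundles of log spaces are logarithmic and relative to $S$. We use the following definitions and theorems of Parker.

**(E1) Explosion** [P2, P3]. Let $W$ be an fs analytic log space, log smooth and saturated over $S$. Its explosion $\mathbf W$ is an exploded manifold whose points are the $S$-maps to $W$ from $p^\dagger=(\operatorname{Spec}\mathbb C,\mathbb C^*\mathfrak t^{[0,\infty)})$. Its topology and tangent bundle are pulled back from $W$. Its polytope at $w$ is
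$$P_w=\operatorname{Hom}(\overline{\mathcal M}_{W,w},\mathbb R_{\ge0}),$$
sliced by $\delta=1$ over the log point.

Smooth real functions on $\mathbf W$ are continuous on $W$ and smooth on each log stratum. Their transversality can be checked stratum by stratum. A smooth map of exploded manifolds is a local isomorphism where it is bijective on tangent spaces and an integral affine isomorphism on polytopes.

The groupoid of stable holomorphic curves in $\mathbf X$ with our discrete data is the groupoid of $p^\dagger$-points of $M$.

**(E2) Linearization** [P5, §2]. Let $f:C\to\mathbf X$ be holomorphic. Write $\mathcal A^0$ for smooth sections, and $\mathcal A^1$ for smooth $(0,1)$-forms vanishing on the edges of $C$. Consider the complex
$$\mathcal A^0(T_C)\to\mathcal A^1(T_C)\oplus\mathcal A^0(f^*T_X)\to\mathcal A^1(f^*T_X),$$
with maps $v\mapsto(-\bar\partial v,\,df\,v)$ and $(\mu,\nu)\mapsto df\,\mu+\bar\partial\nu$. The cokernel of the first map is the tangent space $T_f$ to the stack of smooth curves. The second map induces the linearization $L:T_f\to\mathcal A^1(f^*T_X)$, which is complex linear.

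Let $\phi$ be a family through $f$. Its derivative sends a base vector $w$ to $(\tfrac12j\mathcal L_{\tilde w}j,\,d\phi\,\tilde w)\in T_f$, where $\tilde w$ is a lift of $w$ along $C$. For a holomorphic family of domains, the first entry is $-\bar\partial\tilde w$.

**(E3) Charts** [P5, §§2, 6, 8]. A chart consists of an open substack $\mathcal U$ of smooth curves, a finite rank complex subbundle $V\subset\mathcal A^1$ over $\mathcal U$, and a family over an exploded manifold $\mathbf F$ with a finite group $G$. The quotient $\mathbf F/G$ represents the substack $\{\bar\partial\in V\}$. We write $s$ for the section $\bar\partial$ of $V$ over $\mathbf F$.

At a holomorphic curve $f$, the map $L$ is transverse to $V_f$, and the derivative identifies $T_f\mathbf F$ with $L^{-1}(V_f)$. Since $L$ is complex linear, Parker's orientation is the complex orientation of this space.

The bundle $V$ is *simply generated*. This means that, after choosing a sheet of a finite cover, each family $\phi$ near $f$ comes functorially with a smooth, fibrewise holomorphic *auxiliary map* $b$. It maps the domain to a fixed family $\mathbf A\to\mathbf A_0$ of almost complex exploded manifolds. The bundle $V$ is framed by forms $v_i(b,\phi)$, pulled back from fixed antilinear maps $T_{\rm vert}\mathbf A\to T\mathbf X$ over $\mathbf A\times\mathbf X$ that vanish on integral vectors.

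**(E4) Analysis** [P4, Theorems 1.2 and 1.3, Lemma 1.7]. Linear Cauchy–Riemann operators $\mathcal A^0\to\mathcal A^1$ are Fredholm, with the Riemann–Roch index.

A *simple perturbation* $\bar\partial'$ of $\bar\partial$, on variations $\nu$ of a family, adds a smooth zeroth order term that vanishes on edges. Restrict to variations vanishing on finitely many given sections of the family. Suppose that at $f$ we have $\bar\partial'0=0$, and that the linearization is injective with image complementary to a finite rank subbundle $V_0\subset\mathcal A^1$. Then near $f$ there is a unique small $\nu$ with $\bar\partial'\nu\in V_0$, and it is smooth on the total space.

**(E5) The virtual class** [P5, §7; P6, §§3–5]. If the holomorphic curves form a compact set, an embedded Kuranishi structure exists. We may take it to have finitely many charts, each relatively compact in an extension. The bundles $V$ are nested on overlaps.

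Let $\sigma$ be a small multisection that takes values in $V$ over $\mathcal U$ for every chart. Suppose that each branch of $s-\sigma$ is transverse to zero. Then the weighted zero set of $s-\sigma$ represents $[\mathcal K]$. Integrals of closed refined forms over it depend only on their cohomology classes, and are independent of all choices.

We record two consequences.

**Lemma 2.1.** For a holomorphic bundle $\mathcal E$ on the nodal curve underlying $C$, the complex $\mathcal A^0(\mathcal E)\to\mathcal A^1(\mathcal E)$ computes $H^*(C,\mathcal E)$.

*Proof.* The kernel sheaf is $\mathcal E$, by removal of singularities. Since $\mathcal A^0$ is fine, $H^1(C,\mathcal E)$ injects into the cokernel. The index formula shows that the dimensions agree. ∎

So for a curve $f$ over $x\in M$, the cokernel of $L$ is
$$\mathrm{Ob}_x:=H^1(C,f^*T_X)/df\,H^1(C,T_C).$$
Square brackets will denote classes in this space.

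**Lemma 2.2.** Let $\bar\partial'$ be a simple perturbation on a family with parameter $p$, and suppose $\bar\partial'0=0$ at $f$. There are a smooth family of variations $\nu(p,c)$, for $c\in\mathbb R^k$ small, and a smooth $\mathbb R^l$-valued function $\kappa(p,c)$ with these properties.

- The small solutions of $\bar\partial'\nu=0$ are exactly the $\nu(p,c)$ with $\kappa(p,c)=0$. Here $c$ is the list of values of $\nu$ on finitely many sections.
- If the linearization in $\nu$ and in some Euclidean components $\tau$ of $p$ is onto, then so is the derivative of $\kappa$ in $(c,\tau)$.

*Proof.* Choose enough sections that the linearization is injective on variations vanishing on them. Choose a complement $V_0$ to its image. Choose variations $\nu_c$, linear in $c$, with values $c$ on the sections. Apply (E4) to $\nu_c+\nu$, with $c$ as an extra parameter, and put $\kappa=\bar\partial'\nu(p,c)\in V_0$. The same elimination applied to the linearized equation gives the second property. ∎

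## 3. Algebraic charts

Let $\mathfrak M$ be the stack of all fs log smooth curves of type $(g,n)$ over log schemes over $S$. It has pure dimension $3g-3+n$. The obstruction theory of $M\to\mathfrak M$ is dual to $R\pi_*f^*T_X$. For a square-zero extension over $\mathfrak M$, its obstruction class is the class of the torsor of local extensions of $f$ [GS, §5; Ol, Theorem 5.9].

Choose a global resolution $R\pi_*f^*T_X\simeq[E_0\to E]$ by vector bundles, and let $e=\operatorname{rank}E$. The intrinsic normal cone pulls back to a cone $\mathfrak C\subset E$ of pure dimension $d+e$. By definition [BF],
$$[M]^{\rm vir}=0_E^![\mathfrak C].$$
There are surjections $E_x\to H^1(C,f^*T_X)\to\mathrm{Ob}_x$.

**Lemma 3.1.** Each $x\in M$ has an étale neighbourhood $Z$, with a trivialization $E|_Z=Z\times\mathbb C^e$, of the following form.

- $Z$ is the zero scheme of a map $t=(t_1,\dots,t_e):U\to\mathbb C^e$, where $U$ is smooth over $\mathfrak M$ and has dimension $d+e$.
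- $\mathfrak C|_Z$ is the normal cone $C_{Z/U}$, embedded by $t$.
- Put $I=(t_1,\dots,t_e)$. The obstruction to extending $f$ modulo $I^2$ is the image of $t\in E\otimes I/I^2$.

*Proof.* Embed an affine étale neighbourhood $Z$, with ideal $I$, in a scheme $U$ smooth over $\mathfrak M$. After cutting $U$ by elements of $I$, we may assume that $I/I^2\to\Omega_{U/\mathfrak M}|_Z$ vanishes at $x$.

Locally $[E^\vee\to E_0^\vee]$ is the sum of $[\mathcal O^k\xrightarrow{=}\mathcal O^k]$ and a complex whose differential vanishes at $x$. Represent the obstruction theory by a chain map from the second summand to $[I/I^2\to\Omega_{U/\mathfrak M}|_Z]$. It is bijective on $h^0$ and onto on $h^{-1}$. Hence near $x$ it is bijective in degree $0$, and then onto in degree $-1$.

Replace $U$ by $U\times\mathbb A^k$ and add the identity on the acyclic summands. Lift the resulting surjection $E^\vee\to I/I^2$ to $t$. By Nakayama's lemma the $t_j$ generate $I$ near $x$. Since $T_{U/\mathfrak M}|_Z=E_0$, the assertions follow from the definitions. ∎

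From now on $U$ is an analytic germ at $x$, with the log structure induced from $\mathfrak M$. It is log smooth over $S$ and carries a log curve $\mathcal C\to U$. Replacing $t$ by $-t$ does not change the cone, so sign conventions for obstruction classes are immaterial.

For a modification $M'$, pull back the curve and the obstruction theory. This gives a cone $\mathfrak C'\subset E|_{M'}$ and the class $[M']^{\rm vir}=0^!_E[\mathfrak C']$. Locally $M'$ is the zero scheme $Z'$ of $t$ on a log modification $U'\to U$. As $U'\to U$ is log étale, $U'$ is again smooth over $\mathfrak M$, and $\mathfrak C'=C_{Z'/U'}$.

## 4. The local comparison

**Theorem 4.1.** Let $f$ be an exploded curve over $x\in M$. Let $(U,t)$ be as in Lemma 3.1, and let $(V,\mathbf F/G)$ be any chart containing $f$. Trivialize $V$ by its frame. Then near $(f,0)$ there is a smooth submersion
$$\tau:\mathbf U\times V_f\to\mathbb C^e,\qquad (u,a)\mapsto\tau(u,a),$$
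with the following properties.

(a) $\tau(u,0)=t(u)$.

(b) The oriented exploded manifold $\tau^{-1}(0)$ is isomorphic to a neighbourhood of $f$ in $\mathbf F$. Under this isomorphism $s=a$, and the points over $Z\times0$ correspond to the holomorphic curves that they define.

(c) For every $y\in Z$ near $x$ and every tangent vector $w$ at $(y,0)$,
$$[da(w)]+[d\tau(w)]=0\quad\text{in }\mathrm{Ob}_y .$$

(d) The kernel of $E_x\to\mathrm{Ob}_x$ is $dt(T_xU)$.

Thus the chart $\big(\mathbf U\times V_f,\ (a,\tau)\big)$ reduces to the algebraic chart on $a=0$ and to Parker's chart on $\tau=0$.

### Step 1. A nearly holomorphic family over $U$

The scheme $X$ is covered by Zariski open sets with strict étale maps to standard models. A model is $\mathbb A^k\times\operatorname{Spec}\mathbb C[P]$, cut by $\delta=0$ over the log point. Saturation ensures that $\delta$ is part of a basis of $P^{\rm gp}$.

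For each component of $C=\mathcal C_x$, choose such an open set meeting its image. Let $\Lambda\subset C$ be a finite set that meets every component. Require it to contain the nodes, the marked points, and the points of each component that map outside the chosen open set.

Let $K_1$ be a small closed neighbourhood of $\Lambda$ in $C$, and let $K_0$ be the complement of a smaller open one. Then $K_0\cap K_1$ is a union of annuli. All three compact sets have bases of Stein neighbourhoods in $\mathcal C$.

The universal map on $\mathcal C_Z$ extends to holomorphic log maps $\phi^0$ and $\phi^1$ on neighbourhoods of $K_0$ and $K_1$ in $\mathcal C$. To see this, note that a map to a model is given by $k$ functions and by the images of a basis of $P^{\rm gp}$. At the points of $\Lambda$ these extend as germs, and we choose $K_1$ after these germs. Along $K_0$ the log structure is pulled back from $U$. There we only need to extend functions and units, which Cartan's Theorem B allows. We keep $\delta$ fixed, and finally lift through the étale map.

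Near each point of $f(\Lambda)$, the vector space $\mathbb C^{\dim X}$ acts locally on the model, by translations and by the torus. We write this action additively. Then $\phi^0-\phi^1$ is a vector of functions in $I$ near $K_0\cap K_1$. Modulo $I^2$ it is the Čech cocycle of the obstruction in Lemma 3.1.

Choose cocycles $\xi_j$ on $\mathcal C_Z$ that represent the images in $R^1\pi_*f^*T_X$ of the basis vectors of $E$. Modulo $I^2$, the cocycles $\phi^0-\phi^1$ and $\sum t_j\xi_j$ differ by a coboundary. By Cartan's theorem this coboundary has the form $\sum t_j(\beta_j^0-\beta_j^1)$. Absorb $\beta^0_j-\beta^1_j$ into $\xi_j$, extend $\xi_j$ off $Z$, and absorb the terms in $I^2$. This does not change the class of $\xi_j$ over $Z$, and it gives the exact identity
$$\phi^0-\phi^1=\sum_jt_j\xi_j .$$

Let $\chi$ be a cutoff function on the annuli, equal to $0$ on the side of $\Lambda$ and to $1$ on the other side. Join $\phi^1$ to $\phi^0$ by $\phi^1+\chi\sum t_j\xi_j$. After explosion we obtain a smooth family of curves $\phi_u$, for $u\in\mathbf U$, with
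$$\bar\partial\phi_u=\eta(t(u)),\qquad\text{where}\quad\eta(\tau):=\bar\partial\chi\otimes\sum_j\tau_j\xi_j. \tag{1}$$
The form $\eta(\tau)$ makes sense along every map near $\phi_u$, and it is supported away from the edges. By the Čech–Dolbeault correspondence,
$$\eta(\tau)\ \text{ represents the image of }\tau\in E_y\text{ in }H^1(\mathcal C_y,f^*T_X),\quad\text{for all }y\in Z\text{ near }x. \tag{2}$$

This family also shows that $M$ maps continuously to the topological space of smooth curves. The holomorphic curves therefore form a compact set, so $\mathcal K$ exists.

### Step 2. Its derivative

Let $\Psi:T_xU\to T_f$ be the derivative of the family $\phi$. It is complex linear. Indeed, the family of domains is holomorphic, and $d\phi$ is complex linear along $C$ because $t(x)=0$. Differentiating (1) gives a map
$$(\Psi,dt):T_xU\to H_0:=\{(\dot f,\tau)\in T_f\oplus\mathbb C^e: L\dot f=\eta(\tau)\}. \tag{3}$$

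We claim that (3) is an isomorphism. By Lemma 2.1, the complex index of $L$ is
$$\chi(f^*T_X)-\chi(T_C)=d.$$
By (2), $\eta$ maps onto the cokernel of $L$. So both sides of (3) have dimension $d+e$, and it suffices to prove injectivity.

Suppose $dt(w)=0$ and $\Psi(w)=0$. The first equation says that $w$ is a log tangent vector to $Z$. So $w$ defines a first order deformation of the basic stable log map $x$. The second equation says that $w$ has a lift $\tilde w$ with $\bar\partial\tilde w=0$ and $d\phi\,\tilde w=0$. This holomorphic log vector field along $C$ trivializes the deformation of both the curve and the map. Since $Z\to M$ is strict and étale, $w=0$.

This proves the claim. Projecting (3) to $\mathbb C^e$ proves (d).

### Step 3. Adding the bundle $V$

We construct smooth families $\phi_{u,a}$ and $\tau(u,a)$ such that
$$\bar\partial\phi_{u,a}=a+\eta(\tau(u,a)),\qquad\phi_{u,0}=\phi_u,\qquad\tau(u,0)=t(u). \tag{4}$$
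Here $a$ stands for $\sum a_iv_i(b,\phi_{u,a})$. The auxiliary map $b$ depends on the unknown curve, so we first treat it as a parameter.

Let $b_u$ be the auxiliary map of $\phi_u$. Move it by the flows of lifts of a local frame of $T\mathbf A_0$, and then apply Lemma 2.2 to the unperturbed operator $\bar\partial$. This gives a smooth family $b_{u,w}$, for $w\in\mathbb R^k$, with $b_{u,0}=b_u$. It contains every fibrewise holomorphic map near $b_u$. The parameter $w$ of such a map is read off smoothly from its image in $\mathbf A_0$ and from finitely many of its values.

Now consider the equation
$$\bar\partial\phi=\sum_i a_i\,v_i(b_{u,w},\phi)^{0,1}+\eta(\tau).$$
It is a simple perturbation with parameters $(u,w,a,\tau)$. Its linearization in $(\phi,\tau)$ at the base point is $(\nu,\tau)\mapsto\bar\partial\nu-\eta(\tau)$. This is onto, by (2).

By Lemma 2.2 and the implicit function theorem, the solution set is locally the product of $(u,w,a)$-space with a Euclidean space. Over $a=0$ it has the section $(\phi_u,t(u))$, by (1). Extend this to a section $(\phi_{u,w,a},\tau(u,w,a))$.

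The true auxiliary map of $\phi_{u,w,a}$ is $b_{u,W(u,w,a)}$ for a smooth function $W$. We have $W(u,w,0)=0$, because $\phi_{u,w,0}=\phi_u$. So the equation $w=W(u,w,a)$ has a smooth solution $w(u,a)$. Substituting it gives (4), and in particular (a).

Differentiate (4) at $(y,0)$, where $a$ and $\tau$ both vanish. This shows that $da+\eta(d\tau)$ takes values in the image of $L$. With (2), this proves (c).

### Step 4. Identification with $\mathbf F$

The derivative of (4) at $(f,0)$ is a map from $T_xU\oplus V_f$ to the complex vector space
$$H=\{(\dot f,a,\tau)\in T_f\oplus V_f\oplus\mathbb C^e: L\dot f=a+\eta(\tau)\}.$$
It restricts to the complex isomorphism (3) on $a=0$, and it is the identity on the coordinate $a$. So it is an orientation preserving isomorphism.

Since $L$ is transverse to $V_f$, the complex linear projection $H\to\mathbb C^e$ is onto, with kernel $L^{-1}(V_f)$. Thus $\tau$ is a submersion. The curves over $\tau^{-1}(0)$ satisfy $\bar\partial\phi=a\in V$. By (E3) they are classified by a map
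$$\Phi:\tau^{-1}(0)\to\mathbf F,$$
whose derivative at $(f,0)$ is bijective and preserves orientation.

It remains to compare the polytope $P_x$ with the polytope $P$ of $\mathbf F$ at $f$. By the definition of the basic monoid [GS, §§1.4–1.5], $P_x$ is the space of all vertex positions and edge lengths for tropical curves of the type of $f$. Recording these data for the family over $\mathbf F$ gives an integral affine map $r:P\to P_x$. The composite $P_x\to P\to P_x$ is the identity.

Suppose that an integral vector $w$ is killed by the linear part of $r$. On each component of $C$, it has a unique integral lift $\tilde w$. These lifts agree across the nodes, since the edge lengths are constant along $w$. We have $df\,\tilde w=0$, since the vertex positions are constant. We have $\mathcal L_{\tilde w}j=0$, since integral vectors annihilate smooth real functions. So $w$ maps to zero in $T_f$, and $w=0$ by (E3).

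Hence $r$ is injective, and so it is inverse to the map $P_x\to P$. By (E1), $\Phi$ is a local isomorphism. This proves (b), and Theorem 4.1. ∎

### Proof of Theorem A(1)

Let $R\subset\mathbf U$ be the fibre over $x$. Theorem 4.1 identifies $R$ with the set of points of $\mathbf F$ that are topologically indistinguishable from $f$. It also identifies $Z$ with a neighbourhood in the Hausdorff quotient of $s^{-1}(0)$. Together with (E1), this shows that the map of coarse spaces is bijective, continuous and open.

Let $\Gamma_x=\operatorname{Aut}(x)$, and let $G_x\subset G$ be the stabilizer of $R$. The group $\Gamma_x$ acts on the family over $R$, so (E3) gives a homomorphism $\Gamma_x\to G_x$. It is injective, because $\Gamma_x$ acts faithfully on the underlying curve [GS, Proposition 1.25]. The order of each group is the number of pairs consisting of a point $f'\in R$ and an isomorphism $f\cong f'$. So $\Gamma_x=G_x$.

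The two actions also agree near $x$. Fix $\zeta\in\Gamma_x$. On the curve over a nearby $y\in Z$, it acts as some element $\zeta_y\in G_x$. Suppose that $\zeta_y$ is constant along a sequence $y\to x$. By continuity, this element acts on the curve over $x$ as $\zeta$ does. Faithfulness gives $\zeta_y=\zeta$.

This proves the statement for $M$. Subdividing $P_x$ on both sides proves it for $M'$. ∎

**Lemma 4.2.** For $y\in M'$, the set $\mathfrak C'_y\subset E_y$ is invariant under translation by $\ker(E_y\to\mathrm{Ob}_y)$.

*Proof.* Use the chart centred at the image of $y$ in $M$. By (d), an element of the kernel has the form $(Dt)(y)$ for a holomorphic log vector field $D$ on $U$. This field lifts to $U'$. There it sends $I^k$ into $I^{k-1}$. So it induces a locally nilpotent $\mathcal O_{Z'}$-linear derivation of $\bigoplus I^k/I^{k+1}$. The exponential of this derivation is translation by $Dt$. ∎

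## 5. Equality of the virtual classes

We prove Theorem A(2) and A(3). We may assume $d\ge0$. By linearity and Thom's theorem [Th], we may also assume that $\alpha$ is Poincaré dual to a closed oriented submanifold $W\subset N$ of codimension $2d$.

### Step 1. Matching perturbations

For $x\in M$, apply Theorem 4.1 to an extended chart containing $x$ whose bundle $V$ has the smallest rank. Choose smooth vector fields $w_j$ on $\mathbf U\times V_f$ such that $-d\tau(w_j)$ is the $j$-th basis vector of $\mathbb C^e$. The sections $da(w_j)$ define a smooth bundle map $\lambda_x:\mathbb C^e\to V$ over $\mathbf F$. By (c),
$$[\lambda_x(v)]=[v]\quad\text{in }\mathrm{Ob}_y,\qquad\text{for all }y\in Z\text{ near }x .$$
Extend $\lambda_x$, with values in the same bundle $V$, to the largest chart containing $x$.

Choose an invariant bump function $\rho_x\ge0$ that is positive at $x$. Make its support so small that it meets only charts whose extensions contain $x$. Choose finitely many $x$ such that the sets $\{\rho_x>0\}$ cover $M$. For $v=(v_x)\in\bigoplus_x\mathbb C^e$, define multisections
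$$\sigma^V=\sum_x\rho_x\,\{\zeta\cdot\lambda_x(v_x)\}_{\zeta\in\Gamma_x},\qquad \sigma^E=\sum_x\rho_x\,\{\zeta\cdot v_x\}_{\zeta\in\Gamma_x}.$$
The first is defined on $\mathcal K$, and it takes values in the bundle of each chart. The second is a continuous multisection of $E$ on $M$.

Locally the two have the same finite set of branches $b$, with weights $\mu_b$ summing to $1$. For each branch and each $y\in M$,
$$[\sigma_b^V(y)]=[\sigma^E_b(y)]\quad\text{in }\mathrm{Ob}_y, \tag{5}$$
and the map $v\mapsto\sigma^E_b(y)$ is onto $E_y$.

Pull both multisections back to the subdivision. Theorem 4.1 also pulls back, with $U'$ in place of $U$.

### Step 2. General position

Vary $v$, and move $W$ in a finite-dimensional family of isotopies of $N$ whose vector fields span every tangent space.

Locally, stratify $\mathfrak C'$ into finitely many complex manifolds, each lying over a single log stratum. Arrange that the strata of dimension $d+e$ are open in $\mathfrak C'$. For $(y,c)\in\mathfrak C'$, consider the conditions
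$$c=\sigma_b^E(y),\qquad h(y)\in W .$$
They are smooth on each stratum, and have real codimension $2e+2d$. They are transverse once the parameters are included.

By Sard's theorem, for almost all parameters the solutions avoid the smaller strata and are discrete in the open ones. They also form a closed set. So
$$\Sigma=\{y\in M': h(y)\in W,\ \sigma^E_b(y)\in\mathfrak C'_y\text{ for some }b\}$$
is finite.

By (E3), the cokernel of $ds$ at $y\in M$ is $\mathrm{Ob}_y$. So by (5), the map $s-\sigma_b^V$, regarded as a function of the point and of $v$, is a submersion near $M\times\{0\}$. For small $v$, compactness puts all its zeros in this region.

Apply Sard's theorem again. For almost all parameters, and all small $\varepsilon$ of the form $1/k$, each branch of $s-\varepsilon\sigma^V$ is transverse to zero, and $h$ is transverse to $W$ on its zero set. Fix parameters with all these properties.

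By (E5), this zero set represents $[\mathcal K]$. It meets $h^{-1}(W)$ in finitely many points. These lie in the open strata, because the other strata have real codimension at least $2$. Take $\alpha$ to be a Thom form supported close to $W$. Then $\int_{[\mathcal K]}h^*\alpha$ is the weighted, signed count of these points.

### Step 3. A homotopy between the two equations

Work in a local model $U'\times V_f$, and fix a branch $b$. Extend $\sigma^V_b$ and $h$ to this model, and extend $\sigma_b^E$ continuously from $Z'$ to $U'$. Let $h^\perp$ be the composite of $h$ with oriented local equations for $W$. For $0\le\vartheta\le1$, put
$$\Theta_{\varepsilon,\vartheta}(u,a)=\big(a-\varepsilon(1-\vartheta)\sigma^V_b,\ \ \tau(u,a)-\varepsilon\vartheta\sigma_b^E,\ \ h^\perp\big)\in V_f\times\mathbb C^e\times\mathbb R^{2d}.$$

**Claim.** As $\varepsilon\to0$, with $\vartheta$ arbitrary, the zeros of $\Theta_{\varepsilon,\vartheta}$ accumulate only at points $(y,0)$ with $y\in\Sigma$.

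Write $\tau(u,a)=t(u)+A(u,a)a$, where $A(u,a)=\int_0^1\partial_a\tau(u,ra)\,dr$ is continuous. Take a convergent sequence of zeros with $\varepsilon\to0$, along which $\vartheta$ also converges. Its limit is a point $(y,0)$ with $y\in Z'$ and $h(y)\in W$. Along the sequence,
$$t(u)/\varepsilon\ \longrightarrow\ c:=\vartheta\,\sigma^E_b(y)-(1-\vartheta)A(y,0)\sigma^V_b(y).$$
Every homogeneous equation of the normal cone vanishes on such a limit, so $c\in\mathfrak C'_y$.

By (c) we have $[A(y,0)\sigma^V_b]=-[\sigma^V_b]$. So (5) gives $[c]=[\sigma_b^E(y)]$. Lemma 4.2 now shows that $\sigma^E_b(y)\in\mathfrak C'_y$. This proves the claim.

### Step 4. Local degrees

The complex space $U'\times V_f$ has a fundamental class, whose real dimension equals that of the target of $\Theta$. Fix $y\in\Sigma$ and a small neighbourhood of $(y,0)$. By the claim, for small $\varepsilon$ the degree of $\Theta_{\varepsilon,\vartheta}$ on this neighbourhood is defined and independent of $\vartheta$. Call it $m_{y,b}$.

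At $\vartheta=0$ the second equation is $\tau=0$. By Theorem 4.1(b), $m_{y,b}$ is the signed count of the points from Step 2 that lie on the branch $b$ near $y$. The claim shows that all the points from Step 2 lie near $\Sigma$. Therefore
$$\int_{[\mathcal K]}h^*\alpha=\sum_{y\in\Sigma}\frac1{|\operatorname{Aut}(y)|}\sum_b\mu_b\,m_{y,b}. \tag{6}$$

At $\vartheta=1$ the first equation is $a=0$. Scaling $a$ to zero in the other two entries does not change the zero set. By Theorem 4.1(a), $m_{y,b}$ is therefore the degree of the map
$$(u,c)\mapsto\big(c-\sigma^E_b(u),\ h^\perp(u,0)\big) \tag{7}$$
on the graph $\{c=t(u)/\varepsilon\}\subset U'\times\mathbb C^e$.

These graphs are the fibres of a flat family over the $\varepsilon$-line, whose special fibre is $C_{Z'/U'}=\mathfrak C'$ [Fu, §5.1]. Their fundamental classes specialize to $[\mathfrak C']$, with its multiplicities [Fu, Chapter 19]. By the claim, the zeros of (7) stay near $(y,\sigma_b^E(y))$ as $\varepsilon\to0$. Hence **$m_{y,b}$ is the local degree of (7) on the cycle $[\mathfrak C']$.**

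### Step 5. The algebraic count

In homology, $0_E^![\mathfrak C']$ is the cap product of $[\mathfrak C']$ with the Thom class of $E$. We compute this with the multisection $\sigma^E$, as in [FO].

Locally, take the sum of the Thom classes of the graphs of the $\sigma^E_b$, with weights $\mu_b$. The union of these graphs is finite over $M'$. So the rational cohomology of $E$ with supports in this union vanishes locally below degree $2e$. The local classes therefore glue. Since the weights sum to $1$, the glued class maps to the Thom class in cohomology with fibrewise compact supports.

Multiply this class by the pullback of the Thom class of $W$, and evaluate on $[\mathfrak C']$. The product is supported over $\Sigma$. Its value is the sum of the local degrees of (7), weighted by $\mu_b/|\operatorname{Aut}(y)|$. By Step 4 this is the right side of (6). This proves the formula in Theorem A(2).

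It remains to realize every cohomology class. The coarse space of $M'$ is a compact polyhedron. It is therefore a retract of a closed oriented manifold $N$, namely the double of a regular neighbourhood in a Euclidean space. Using a partition of unity on $\mathcal K'$, approximate the inclusion into $N$ by a smooth map $h$ defined near $M'$. Then $H^*(N;\mathbb R)\to H^*(M';\mathbb R)$ is onto. This completes the proof of Theorem A(2).

### Step 6. Individual tropical curves

Over the log point, the irreducible components of $U$ at $x$ correspond to the vertices of $P_x$. Each vertex is a rigid tropical curve. Let $U_\gamma$ be the union of the components whose tropical curve is $\gamma$.

The cones $C_{Z\cap U_\gamma/U_\gamma}$ glue to a cycle $\mathfrak C_\gamma$. The class $0^!_E[\mathfrak C_\gamma]$ is the virtual pullback of the corresponding components of the stack of maps to the Artin fan of $X$. This is the $\gamma$-term in the decomposition of [ACGS], summed over distributions of the curve class.

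Parker's $\gamma$-term is the integral over the part of $[\mathcal K]$ with tropical curve $\gamma$. It is invariantly defined for closed forms generated by functions [P6, §7], and $h^*\alpha$ is such a form. So it counts those points from Step 2 that lie over $U_\gamma$.

Steps 3–5 apply without change to the cycle $[U_\gamma]$ in place of $[U]$. This proves Theorem A(3). ∎

## 6. Refined cohomology

We prove Theorem B. Recall that a form is *refined* if it locally pulls back to a form in the complex $\Omega^*$ under a complete, surjective, equidimensional submersion [P1, Definition 9.1]. For stacks we work in uniformizing charts and take invariants.

### Step 1. Standard covers

Consider a chart $O=\mathbb R^k\times\mathbf T^m_Q$ with $Q=[0,\infty)^m$. A *standard cover* of $O$ is obtained by taking $N$-th roots of the $m$ coordinates and subdividing $Q$ by finitely many hyperplanes $\ell_i=c_i$. Here $\ell_i$ is integral linear and $c_i$ is real. We include the coordinate hyperplanes.

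A form is refined if and only if it locally pulls back to $\Omega^*$ on a standard cover. One direction is clear. For the other, let $r:O'\to O$ be a submersion as in the definition.

Since $r$ is complete, after shrinking $O$ finitely many closed polytopes describe $O'$. Each of them maps injectively to $Q$. Choose hyperplanes so that the image of every face is a union of cells. Choose $N$ divisible by all the lattice indices. The base change of $r$ to this standard cover is surjective, bijective on tangent spaces, and an isomorphism on polytopes. By (E1) it is a surjective local isomorphism. So the form lies in $\Omega^*$ on the standard cover.

Since a log blow-up $Y'\to Y$ is proper, it follows that $\operatorname{Expl}Y'$ and $\operatorname{Expl}Y$ have the same refined forms.

### Step 2. A Poincaré lemma

*If every $\ell_i$ is nonnegative on $Q$, then the cohomology of $\Omega^*$ on the standard cover is $\mathbb R$, in degree $0$.*

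Taking roots only rescales the subdivision, so we may ignore it. For a closed cell $\sigma$, let $O_\sigma$ be the open set of points with tropical part in $\sigma$. Let $e_1,\dots,e_m$ be the standard basis, and put
$$Q_j=\{q\in Q:\ell_i(q)>c_i\text{ whenever }\ell_i(e_j)>0\},\qquad Q_J=\bigcup_{j\in J}Q_j .$$
Because $\ell_i\geq0$, the recession cone of $\sigma$ is spanned by those $e_j$ for which the relative interior $\sigma^\circ$ lies in $Q_j$.

Let $d\theta_j$ be the angular form of the $j$-th coordinate. Now $O_\sigma$ is the product of a standard chart with copies of $\mathbb C^*$. By [P1, Lemma 4.1] and Mayer–Vietoris for those factors, $H^*(O_\sigma)$ has the basis
$$d\theta_J=\bigwedge_{j\in J}d\theta_j,\qquad\text{for those }J\subset\{1,\dots,m\}\text{ with }\sigma^\circ\cap Q_J=\emptyset .$$

These forms are compatible with restriction to faces. So the cohomology of the standard cover is the derived limit of their spans over the poset of cells, and it splits as a sum over $J$.

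The $J$-summand is the cohomology of the poset of all cells, relative to the subposet of cells with interior in $Q_J$. Open stars of cells are contractible, so this summand is $H^*(Q,Q_J)$, shifted by $|J|$. The sets $Q_j$ are convex and have a common point. So $Q_J$ is contractible when $J\ne\emptyset$. Only $J=\emptyset$ contributes, and it contributes $\mathbb R$.

### Step 3. Passing to the limit

Let $\widehat Y=\varprojlim Y'$ be the inverse limit of the coarse spaces. It is compact Hausdorff. Let $\mathcal R^k$ be the direct limit on $\widehat Y$ of the pullbacks of the sheaves of refined $k$-forms on the $Y'$.

The sheaves on the $Y'$ are fine, and sheaf cohomology commutes with such limits of compact Hausdorff spaces. So $\mathcal R^k$ is acyclic. By Step 1, its global sections are the refined $k$-forms on $\operatorname{Expl}Y$.

Take a germ of a closed refined form, defined on a standard cover. The cone complex of a simple normal crossings pair embeds in an orthant, so the functions $\ell_i$ extend to the whole complex. Subdivide along the hyperplanes $\ell_i=0$ and resolve. On each cone of the resulting blow-up, every $\ell_i$ has a constant sign, which we may take to be nonnegative.

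By Step 2, the form is locally exact on this blow-up, or locally constant if it has degree $0$. The primitive descends from the standard cover after averaging over roots of unity.

Hence $\mathcal R^*$ is an acyclic resolution of $\mathbb R$, and
$${}^rH^*(\operatorname{Expl}Y)=H^*(\widehat Y;\mathbb R)=\varinjlim H^*(Y';\mathbb R).$$
Smooth forms on $Y'$ map into this resolution, so the isomorphism is the one stated. ∎

## 7. Consequences

**Proof of Corollary C.** By Theorem B, $\theta$ is cohomologous to a smooth form on some $Y'$. As in §5, Step 5, this form is cohomologous to a pullback from a closed oriented manifold. The subdivision $\mathcal K'\times_{\operatorname{Expl}Y}\operatorname{Expl}Y'$ maps smoothly to $Y'$ and corresponds to $M''$.

A power of each cotangent line bundle has trivial isotropy action near $M$. It is therefore generated there by finitely many smooth sections. So a multiple of its Chern form is cohomologous to a pullback from a projective space. Apply Theorem A to the product of these maps. ∎

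**Corollary D (algebraicity).** For an algebraic map $\mathrm{ev}$, Parker's Gromov–Witten class $\mathrm{ev}_!(1)\in{}^rH^*(\operatorname{Expl}Y)$ is the class of the rational algebraic cycle $\mathrm{ev}_*[M'\times_YY']^{\rm vir}$, for every sufficiently fine $Y'$.

*Proof.* By Theorem B, the class is represented on every sufficiently fine $Y'$. By Corollary C, it pairs with $H^*(Y')$ as the cycle does. Poincaré duality on $Y'$ finishes the proof. ∎

**Corollary E (symplectic invariance).** Suppose that two smooth projective simple normal crossings pairs are the ends of a smooth family $(X,D,\omega_t,J_t)$. Here $\omega_t$ is symplectic and tames $J_t$, and $J_t$ is $\bar\partial$-log compatible with $D$ in the sense of [P3, §14]. The intermediate $J_t$ need not be integrable.

Then the two pairs have the same logarithmic Gromov–Witten invariants. This holds in all genera and for all contact orders, with descendants and with insertions from any log blow-up of $\overline{\mathcal M}_{g,n}\times X^n$. (The first factor is omitted in the unstable range.)

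*Proof.* The explosions form a family over $[0,1]$, and the moduli stack is proper over $[0,1]$ by [P7]. So Parker's invariants are constant in the family [P6]. Apply Corollary C at both ends. ∎

Symplectic invariance of this kind was anticipated in [FMZ]. For the relation between families of $\bar\partial$-log compatible structures and isotopies of symplectic normal crossings divisors, see [P6, §1].

Finally, by Theorem A(3), Parker's tropical gluing formula [P8] computes the individual terms of the algebraic decomposition formula [ACGS].
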